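\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Singularities of the unstable obstacle problem]{Degenerate and logarithmic singularities of the unstable obstacle problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary nontrivial solutions of the unstable obstacle problem $-\Delta u=\chi_{\{u>0\}}$ in a domain of $\R^N$. Without assuming minimality or non-degeneracy, we prove that the singular set is countably $(N-2)$-rectifiable. We also classify, in every dimension, the singular points at which $u$ grows faster than quadratically: the blow-up is unique and is an explicit multiple of $|y|^2/k-|z|^2/l$, with $y\in\R^k$ and $z\in\R^l$. In the plane, degenerate points have integer or half-integer order. The rectifiability theorem extends to sublinear equations with Lipschitz coefficients and different powers in the two phases.
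\end{abstract}

\maketitle

\section{Introduction}

Unique continuation is the first step towards a description of the zero set of a solution to an elliptic equation. Let $\Omega\subset\R^N$, $N\ge2$, be a domain. The zero set of a function $u\in C^1(\Omega)$ is a $C^1$ hypersurface away from the \emph{singular set}
\[
\Sigma(u):=\{x\in\Omega:\ u(x)=0,\ \nabla u(x)=0\}.
\]
If $u\not\equiv0$ solves $-\Delta u=V(x)u$ with $V$ bounded, then $u$ is asymptotic to a nonzero harmonic polynomial at each zero, and $\Sigma(u)$ is \emph{countably $(N-2)$-rectifiable} \cite{CF,Han}. This means that, up to an $\cH^{N-2}$-null set, it is covered by countably many Lipschitz images of $\R^{N-2}$. For $N=2$ it means that the set is countable.

The linear theory does not apply to the sublinear equation
\begin{equation}\label{eq:pq}
-\Delta u=\lambda_+(u^+)^{p-1}-\lambda_-(u^-)^{q-1},\qquad p,q\in[1,2),\quad\lambda_+>0,\quad\lambda_-\ge0,
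\end{equation}
where $(u^\pm)^0$ stands for $\chi_{\{\pm u>0\}}$. Soave and Weth \cite{SW} found that the sign of the nonlinearity is nevertheless enough to give unique continuation from open sets, for a class of equations which contains \eqref{eq:pq} when $\lambda_->0$. Strong versions were proved by R\"uland \cite{Ru} and by Soave and Terracini \cite{ST}. When $p=q$ and $\lambda_->0$, the latter also showed that every solution is non-degenerate, and deduced that $\Sigma(u)$ has Hausdorff dimension at most $N-2$.

Non-degeneracy is lost when the two phases are not balanced. The basic example is the \emph{unstable obstacle problem}
\begin{equation}\label{eq:uop}
-\Delta u=\chi_{\{u>0\}}\qquad\text{in }\Omega,
\end{equation}
which arises in solid combustion and, for $N=2$, describes steady vortex patches. Its natural scaling is quadratic, but Andersson and Weiss \cite{AW} showed that solutions can depart from this scaling in both directions. There are \emph{degenerate} points, where $u(x)=o(|x-x_0|^2)$, and there are singular points where $u(x)/|x-x_0|^2$ is unbounded.

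Monneau and Weiss \cite{MW} proved that $\Sigma(u)$ has dimension at most $N-2$ for non-degenerate solutions of \eqref{eq:uop}. Partial regularity for arbitrary solutions was left open; see the open questions in \cite{AW} and the introduction of \cite{ST}. Likewise, for \eqref{eq:pq} with $p<q$, Soave and Tortone \cite{STo} estimated the dimension of $\Sigma(u)$ for local minimizers and constructed degenerate solutions, to which that estimate does not apply. Our first result removes the extra assumptions.

\begin{theorem}\label{thm:rect}
If $u\in H^1_\loc(\Omega)$ is a weak solution of \eqref{eq:uop} and $u\not\equiv0$, then $\Sigma(u)$ is countably $(N-2)$-rectifiable. In particular, its Hausdorff dimension is at most $N-2$.
\end{theorem}

The points of more than quadratic growth were analysed by Andersson, Shahgholian and Weiss for $N=2$ in \cite{ASW1} and for $N=3$ in \cite{ASW2}. They proved that the blow-up is unique, and discovered that in $\R^3$ only three harmonic polynomials can occur, up to rotations and positive factors. For $N\ge4$ they treated the singularities of codimension two \cite{ASW3}. We obtain the complete list in every dimension, also in the presence of a second phase. For integers $k,l\ge1$ with $k+l\le N$, put
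\[
P_{k,l}(x):=\frac1k\sum_{i=1}^kx_i^2-\frac1l\sum_{i=k+1}^{k+l}x_i^2,\qquad
c_{k,l}:=\frac{k^{k/2}\,l^{l/2}}{(k+l)^{(k+l)/2}\,\mathrm B(\frac k2,\frac l2)},
\]
where $\mathrm B$ is the Beta function.

\begin{theorem}\label{thm:log}
Let $u$ be a weak solution of \eqref{eq:pq} with $p=q=1$, and let $x_0\in\Sigma(u)$. Then either $|u(x)|\le C|x-x_0|^2$ near $x_0$, or there are $k,l\ge1$ with $k+l\le N$ and an orthogonal matrix $O$ such that
\[
\frac{u(x_0+rx)}{r^2|\log r|}\to(\lambda_++\lambda_-)\,c_{k,l}\,P_{k,l}(Ox)\qquad\text{in $C^1_\loc(\R^N)$ as $r\to0^+$.}
\]
Every such pair $(k,l)$ occurs for some solution in a ball.
\end{theorem}

To describe degenerate points we normalize differently. We write
\[
m(x_0,r):=\frac1{|B_r|}\int_{B_r(x_0)}u^2,\qquad u_{x_0,r}(x):=\frac{u(x_0+rx)}{\sqrt{m(x_0,r)}},
\]
and we call the weak $H^1_\loc(\R^N)$ limits of $u_{x_0,r_n}$, $r_n\to0^+$, the \emph{blow-up limits} at $x_0$.

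\begin{theorem}\label{thm:plane}
Let $N=2$, and let $x_0$ be a degenerate point of a solution $u\not\equiv0$ of \eqref{eq:uop}. Then there is an integer $k\ge4$ such that every blow-up limit at $x_0$ has the form $-|\re(az^{k/2})|$ with $a\in\mathbb C\setminus\{0\}$. If $k\ge5$, then $r^{-k/2}u(x_0+rz)$ converges in $L^2_\loc(\R^2)$, as $r\to0^+$, to a function of this form.
\end{theorem}

Thus the positive phase collapses at a degenerate point, and the blow-up limits solve neither \eqref{eq:uop} nor the Laplace equation. This is the obstruction to the usual dimension reduction. Our proof of Theorem~\ref{thm:rect} does not require a limit equation, nor strong compactness of general blow-up sequences. It applies equally to
\begin{equation}\label{eq:gen}
-\dive(A(x)\nabla u)=V(x)u+f(x,u)\qquad\text{in }\Omega
\end{equation}
under the following hypotheses.
\begin{itemize}
\item[(A1)] $A:\Omega\to\R^{N\times N}$ is locally Lipschitz, symmetric and positive definite.
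\item[(A2)] $V\in L^\infty_\loc(\Omega)$.
\item[(A3)] $f(x,s)=\sum_{j=1}^Jc_j(x)\,|s|^{q_j-2}s\,\chi_{\{\eps_js>0\}}$, where $q_j\in[1,2)$, $\eps_j\in\{-1,1\}$, and the functions $c_j$ are positive and locally Lipschitz.
\end{itemize}
The two phases may carry different powers, and one of them may carry none.

\begin{theorem}\label{thm:gen}
Assume (A1)--(A3), and let $u\in H^1_\loc(\Omega)$, $u\not\equiv0$, be a weak solution of \eqref{eq:gen}.
\begin{itemize}
\item[(i)] Every $x_0\in\Sigma(u)$ has an order
\[
\beta=\lim_{r\to0^+}\frac{\log m(x_0,r)}{2\log r}\in[2,\infty).
\]
The functions $u_{x_0,r}$ are bounded in $H^1_\loc(\R^N)$ as $r\to0^+$, and all blow-up limits are nonzero and homogeneous of degree $\beta$.
\item[(ii)] If both signs occur among the $\eps_j$, then $m(x_0,r)\ge c\,r^{4/(2-q)}$ for small $r$, where $c>0$ and $q:=\max_\pm\min\{q_j:\eps_j=\pm1\}$.
\item[(iii)] $\Sigma(u)$ is countably $(N-2)$-rectifiable.
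\end{itemize}
\end{theorem}

\begin{remark}
Theorem~\ref{thm:gen} contains Theorem~\ref{thm:rect} and covers every nontrivial solution of \eqref{eq:pq}. Linear and superlinear terms of either sign can be included in $V$ if $u$ is locally bounded. The dimension $N-2$ is optimal, as one sees by adding dummy variables to the planar example with $k=l=1$ in Theorem~\ref{thm:log}.
\end{remark}

The proofs draw on several earlier ideas. We start from the differential identities of \cite{SW} and use a family of Weiss-type functionals as in \cite{ST}. The frequency formula at degenerate points is modelled on the one found by Varvaruca and Weiss \cite{VW} for water waves. The passage from a monotonicity formula to rectifiability follows the strategy of Naber and Valtorta \cite{NV}, with the shortcut of De Lellis and Fleschler \cite{DF}; see \cite{DMSV,KW} for other uses of this strategy with a frequency. To these we add a square-summable estimate for the failure of homogeneity at every singular point, and the observation that one-dimensional blow-ups are excluded by the sign condition $sf(x,s)\ge0$ alone.

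In Theorem~\ref{thm:log}, the idea of following the quadratic part of $u$ through the scales is taken from \cite{ASW1,ASW2}. We find the equilibria of the resulting flow by using the unimodality of Gaussian quadratic forms. A similar device appears in the work of Sz\'ekely and Bakirov \cite{SB} on extremal probabilities.

We do not prove that $\cH^{N-2}(\Sigma(u))$ or $\cH^{N-1}(\{u=0\})$ is locally finite for solutions of \eqref{eq:uop}. Nor do we prove uniqueness of blow-ups beyond the cases in Theorems~\ref{thm:log} and~\ref{thm:plane}.

Section~\ref{sec:model} contains the proof of Theorem~\ref{thm:log}. Section~\ref{sec:general}, which is independent of it, contains the proof of Theorem~\ref{thm:gen}. Theorem~\ref{thm:plane} is deduced in the Appendix.

\section{The model problem}\label{sec:model}

In this section $f(s):=\lambda_+\chi_{\{s>0\}}-\lambda_-\chi_{\{s<0\}}$ and $\lambda:=\lambda_++\lambda_-$. We assume that $-\Delta u=f(u)$ in $B_{2R}$ and that $0\in\Sigma(u)$. If $\Gamma$ denotes the fundamental solution of $\Delta$, then
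\begin{equation}\label{eq:potential}
u=-\Gamma*\bigl(\chi_{B_{2R}}f(u)\bigr)+h\qquad\text{with $h$ harmonic in $B_{2R}$.}
\end{equation}
By the Calder\'on--Zygmund theory, $D^2u\in BMO(B_R)$.

Let $\mathcal S$ be the space of symmetric trace-free $N\times N$ matrices with the Euclidean norm, and let $\sigma$ be the uniform probability measure on the unit sphere. For $M\in\mathcal S\setminus\{0\}$ we define
\[
G(M):=N\int(M\omega\cdot\omega)^+\,d\sigma,\qquad
K(M):=\int_{\{M\omega\cdot\omega>0\}}(N\omega\otimes\omega-I)\,d\sigma.
\]
The function $G$ is positive, homogeneous of degree one and of class $C^1$ on $\mathcal S\setminus\{0\}$, with gradient $K$. By reflection symmetry, $K(M)$ is diagonal in every orthonormal eigenbasis of $M$.

For $t\ge t_0:=-\log R$, let $M(t)\in\mathcal S$ be the trace-free part of the mean value of $D^2u$ over $B_r$, where $r=e^{-t}$.

\begin{lemma}\label{lem:flow}
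The function $M$ is Lipschitz. There is a constant $C_0$, depending only on $N$, $\lambda$ and a bound for the $BMO(B_R)$ seminorm of $D^2u$, such that
\begin{equation}\label{eq:approx}
\bigl\|r^{-2}u(rx)-\tfrac12M(t)x\cdot x\bigr\|_{C^1(\overline{B_1})}\le C_0
\end{equation}
and, for a.e.\ $t$ with $M(t)\ne0$,
\begin{equation}\label{eq:flow}
|\dot M-\lambda K(M)|\le C_0|M|^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The function in \eqref{eq:approx} vanishes at $0$ together with its gradient. Its Hessian is bounded in $L^{2N}(B_1)$, by the John--Nirenberg inequality and because $|\Delta u|\le\lambda$. Morrey's inequality gives \eqref{eq:approx}.

The mean value of $D^2h$ over $B_r$ does not depend on $r$. The $C^{1,1}$ function $\Gamma*\chi_{B_r}/|B_r|$ equals $\Gamma$ outside $B_r$, and its Hessian is a multiple of $I$ inside $B_r$. Hence \eqref{eq:potential} gives
\[
M(t)=D^2h(0)-\int_{B_{2R}\setminus B_r}D^2\Gamma\,f(u)\,dx,\qquad\text{where}\quad
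D^2\Gamma(\rho\omega)=\frac{I-N\omega\otimes\omega}{|\partial B_1|\,\rho^N}.
\]
It follows that
\[
\dot M(t)=\int(N\omega\otimes\omega-I)\,f(u(r\omega))\,d\sigma.
\]
If $u(r\omega)$ is replaced by $M\omega\cdot\omega$, this integral becomes $\lambda K(M)$, because $N\omega\otimes\omega-I$ has mean zero. By \eqref{eq:approx}, the replacement only affects the set $\{|M\omega\cdot\omega|\le C\}$. The $\sigma$-measure of this set is at most $|\{x\in B_1:|Mx\cdot x|\le C\}|/|B_1|$. This is at most $C'|M|^{-1/2}$, as one sees by integrating first along an eigenvector whose eigenvalue has maximal modulus.
\end{proof}

The key point is to determine the self-similar solutions of $\dot M=\lambda K(M)$.

\begin{proposition}\label{prop:equilibria}
Suppose that $M\in\mathcal S\setminus\{0\}$ and $K(M)=\kappa M$ for some $\kappa\in\R$. Then there are $k,l\ge1$ such that, in suitable orthonormal coordinates, $Mx\cdot x$ is a positive multiple of $P_{k,l}(x)$ and
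\[
\tfrac12K(M)x\cdot x=c_{k,l}P_{k,l}(x).
\]
\end{proposition}

\begin{proof}
We have $\kappa=G(M)/|M|^2>0$. We may take $M$ diagonal, with entries $a_1,\dots,a_N$. Both signs occur among them. Let $X$ be a standard Gaussian vector in $\R^N$, and let $\rho$ be the density of $Q:=\sum_ia_iX_i^2$. Since $|X|$ and $X/|X|$ are independent,
\begin{equation}\label{eq:gauss}
K(M)_{ii}=\mathbb E\bigl[(X_i^2-1)\chi_{\{Q>0\}}\bigr].
\end{equation}
Multiplying the chi-square density with one degree of freedom by its variable produces the one with three degrees of freedom. The latter is the density of $X_i^2+2Y$, where $Y$ is a standard exponential variable independent of $X$. Therefore
\[
K(M)_{ii}=\mathbb P(Q+2a_iY>0)-\mathbb P(Q>0)=\pm\int_0^\infty\rho(\mp s)\,e^{-s/(2|a_i|)}\,ds
\]
if $\pm a_i>0$. The equation $K(M)_{ii}=\kappa a_i$ thus reads
\begin{equation}\label{eq:laplace}
\int_0^\infty\Bigl(\rho(\mp s)-\frac\kappa2\Bigr)e^{-s/(2|a_i|)}\,ds=0\qquad\text{if }\pm a_i>0.
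\end{equation}

Gamma distributions are self-decomposable, and this property is preserved by real multiples and independent sums. By Yamazato's theorem \cite{Ya}, every self-decomposable distribution on $\R$ is unimodal. So $\rho$ can be chosen non-decreasing up to some point and non-increasing afterwards, and then $\{\rho>\kappa/2\}$ is a bounded interval. Since \eqref{eq:laplace} holds with both signs, this interval has endpoints $s_-<0<s_+$. The function
\[
\tau\mapsto\int_0^\infty\Bigl(\rho(s)-\frac\kappa2\Bigr)e^{\tau(s_+-s)}\,ds,\qquad\tau>0,
\]
is strictly increasing, because $(\rho(s)-\kappa/2)(s_+-s)$ is nonnegative for $s>0$ and positive on $(0,s_+)$. It therefore has at most one zero. By \eqref{eq:laplace}, all negative $a_i$ coincide. The same argument on the other half-line shows that all positive $a_i$ coincide. As $M$ is trace-free, $Mx\cdot x$ is a positive multiple of some $P_{k,l}$ after reordering the coordinates.

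It remains to compute the constant. Let $S:=\sum_{i\le k+l}X_i^2$ and $U:=S^{-1}\sum_{i\le k}X_i^2$. Then $U$ is independent of $S$ and has the Beta distribution with parameters $\frac k2,\frac l2$. Moreover, $Q>0$ exactly when $(k+l)U>k$. By \eqref{eq:gauss},
\begin{align*}
\sum_{i\le k}K(M)_{ii}&=\mathbb E\bigl[\bigl((k+l)U-k\bigr)^+\bigr]\\
&=-\frac2{\mathrm B(\frac k2,\frac l2)}\int_{k/(k+l)}^1\frac d{ds}\bigl(s^{k/2}(1-s)^{l/2}\bigr)\,ds=2c_{k,l}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
We take $x_0=0$. By \eqref{eq:flow} and since $K(M)\cdot M=G(M)\ge c|M|$, there is $L_0=L_0(N,\lambda,C_0)$ such that $\frac d{dt}|M|\ge c\lambda/2$ a.e.\ on $\{|M|\ge L_0\}$. If $|M|\le L_0$ for all $t$, then \eqref{eq:approx} gives the first alternative. Otherwise $|M(t)|$ is comparable to $t$ for large $t$, and $\Theta:=M/|M|$ satisfies
\begin{equation}\label{eq:theta}
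\dot\Theta=\frac\lambda{|M|}K^\top(\Theta)+O(t^{-3/2}),\qquad K^\top(\Theta):=K(\Theta)-G(\Theta)\Theta.
\end{equation}
Consequently $\frac d{dt}G(\Theta)=\lambda|M|^{-1}|K^\top(\Theta)|^2+O(t^{-3/2})$, and so
\[
\int^\infty|K^\top(\Theta)|^2\,\frac{dt}t<\infty.
\]
Since $|\dot\Theta|\le C/t$, the function $K^\top(\Theta)$ is uniformly continuous in $\log t$. Hence it tends to zero, and Proposition~\ref{prop:equilibria} applies to every limit point of $\Theta$. The ordered list of eigenvalues of $\Theta(t)$ thus has a finite and connected limit set, so it converges. Its limit consists of a number $a_+>0$ repeated $k$ times, a number $a_-<0$ repeated $l$ times, and possibly zeros.

Let $\Pi_\pm(\Theta)$ be the spectral projections associated with the eigenvalues close to $a_\pm$. They are smooth functions of $\Theta$ near the compact set of matrices with the limiting eigenvalues. Their derivatives in the direction $K^\top(\Theta)$ vanish, because $\Theta$ and $K^\top(\Theta)$ can be diagonalized simultaneously. By \eqref{eq:theta},
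\[
\frac d{dt}\Pi_\pm(\Theta(t))=O(t^{-3/2}).
\]
So both projections converge, and $\Theta(t)$ has a limit $\Theta_\infty$. Now \eqref{eq:flow} gives $M(t)/t\to\lambda K(\Theta_\infty)$, and the second alternative follows from \eqref{eq:approx} and Proposition~\ref{prop:equilibria}.

To construct examples we use a fixed point argument in a symmetry class, as in \cite{AW}. We may assume $N=k+l$, since dummy variables can be added. Let $f_\eps$ be continuous, with $|f_\eps|\le\lambda$ and $f_\eps(s)=f(s)$ for $|s|\ge\eps$. For $L>0$, consider the map
\[
v\mapsto LP_{k,l}+w-w(0),\qquad w:=-\Gamma*\bigl(\chi_{B_1}f_\eps(v)\bigr),
\]
on the $O(k)\times O(l)$-invariant functions in $C(\overline{B_1})$. It is continuous and has relatively compact range, so it has a fixed point. Letting $\eps\to0$ along a sequence, we obtain an invariant function
\[
u=LP_{k,l}+w-w(0),\qquad w=-\Gamma*(\chi_{B_1}\xi),\quad|\xi|\le\lambda,
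\]
with $\xi=f(u)$ a.e.\ on $\{u\ne0\}$. As $u\in W^{2,2}(B_1)$, we also have $\xi=-\Delta u=0=f(u)$ a.e.\ on $\{u=0\}$. Thus $u$ is a solution. It is even and vanishes at $0$, so $0\in\Sigma(u)$.

With $R=1/2$, the constant $C_0$ is independent of $L$, and $M(t_0)-LD^2P_{k,l}$ is bounded independently of $L$. For large $L$, the second alternative therefore holds and $|M(t)|>L_0$ for all $t\ge t_0$. By symmetry and continuity, $M(t)$ is always a positive multiple of $D^2P_{k,l}$.
\end{proof}

\section{The general case}\label{sec:general}

We now assume (A1)--(A3) and fix a weak solution $u\not\equiv0$ of \eqref{eq:gen}. By elliptic regularity, $u\in W^{2,p}_\loc(\Omega)\cap C^{1,\alpha}_\loc(\Omega)$ for all $p<\infty$ and $\alpha<1$. For $L>1$, we measure the failure of homogeneity by
\[
\cE_L(x,r):=\min_{\nu\in\R}\int_{B_L\setminus B_{1/L}}|\xi\cdot\nabla u_{x,r}(\xi)-\nu u_{x,r}(\xi)|^2\,d\xi.
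\]
Theorem~\ref{thm:gen} will be reduced to the following statement about a single point.

\begin{proposition}\label{prop:point}
The function $u$ does not vanish identically on any ball. At every $x_0\in\Sigma(u)$, assertions (i) and (ii) of Theorem~\ref{thm:gen} hold, and for every $L>1$ there is $r_0>0$ such that
\begin{equation}\label{eq:dini}
\lim_{r\to0^+}\cE_L(x_0,r)=0,\qquad\int_0^{r_0}\cE_L(x_0,r)\,\frac{dr}r<\infty.
\end{equation}
\end{proposition}

The reduction uses two results from geometric measure theory, in which $d$ is an integer with $1\le d<N$.
\begin{itemize}
\item[(R1)] (Azzam and Tolsa \cite{AT}.) Let $\mu$ be a finite Borel measure on $\R^N$ whose upper $d$-dimensional density is positive and finite $\mu$-a.e. Put
\[
\mathcal J_\mu(x,r):=\inf_\Pi\,r^{-d-2}\int_{B_r(x)}\dist(y,\Pi)^2\,d\mu(y),
\]
where $\Pi$ ranges over affine $d$-planes. If $\int_0^1\mathcal J_\mu(x,r)\,dr/r<\infty$ for $\mu$-a.e.\ $x$, then $\mu$ is concentrated on a countably $d$-rectifiable set.
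\item[(R2)] (De Lellis and Fleschler \cite{DF}.) A Borel set in $\R^N$ is countably $d$-rectifiable if all its compact subsets of finite $\cH^d$ measure are.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:gen}, assuming Proposition~\ref{prop:point}]
Only (iii) has to be shown. We may suppose $N\ge3$. Indeed, for $N=2$ we add a dummy variable and note that $\Sigma(u)\times\R$ has $\sigma$-finite $\cH^1$ measure only if $\Sigma(u)$ is countable.

Let $\mathcal A:=B_4\setminus\overline{B_3}$. For $x\in\Sigma(u)$ we consider the quadratic form
\[
Q_{x,r}(e,c):=\int_{\mathcal A}|e\cdot\nabla u_{x,r}+c\,u_{x,r}|^2,\qquad(e,c)\in\R^N\times\R,
\]
with eigenvalues $\Lambda_1(x,r)\le\dots\le\Lambda_{N+1}(x,r)$. We claim that
\begin{equation}\label{eq:gap}
\liminf_{r\to0^+}\Lambda_{N-1}(x,r)>0.
\end{equation}
If not, there are $r_n\to0$ and a subspace $Y\subset\R^{N+1}$ of dimension $N-1$ such that $Q_{x,r_n}\to0$ on $Y$ and $v_n:=u_{x,r_n}$ converges to a blow-up limit $v$. The convergence is strong in $L^2_\loc$, and $v\not\equiv0$ is homogeneous of degree $\beta\ge2$.

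For $(e,c)\in Y$ we have $e\cdot\nabla v+cv=0$ in $\mathcal A$. The two terms are homogeneous of different degrees, so $c=0$ and $e\cdot\nabla v=0$ in $\R^N$. Hence $Y=\omega^\perp\times\{0\}$ for a unit vector $\omega$. Changing the sign of $\omega$ if necessary, we have $v(\xi)=a(\xi\cdot\omega)^\beta$ on $\{\xi\cdot\omega>0\}$, with $a\ne0$.

The derivatives of $v_n$ in the directions of $\omega^\perp$ converge strongly in $L^2(\mathcal A)$. So does $\xi\cdot\nabla v_n$, by the first part of \eqref{eq:dini}; the minimizing values of $\nu$ are bounded because $v\not\equiv0$ in $\mathcal A$. Therefore $\nabla v_n\to\nabla v$ strongly in $L^2_\loc(\mathcal A^+)$, where $\mathcal A^+:=\mathcal A\cap\{\xi\cdot\omega>0\}$. Let $0\le\zeta\in C_c^\infty(\mathcal A^+)$, $\zeta\not\equiv0$. Since $uf(\cdot,u)\ge0$, the equation gives
\[
\int A(x+r_n\xi)\nabla v_n\cdot\nabla(\zeta v_n)\,d\xi\ge-Cr_n^2\int\zeta v_n^2\,d\xi.
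\]
In the limit we obtain
\[
0\le\int A(x)\nabla v\cdot\nabla(\zeta v)\,d\xi=-\beta(\beta-1)a^2\,(A(x)\omega\cdot\omega)\int\zeta\,(\xi\cdot\omega)^{2\beta-2}\,d\xi<0.
\]
This contradiction proves \eqref{eq:gap}.

It follows that $\Sigma(u)$ is the union of the Borel sets $\Sigma_i$, $i\ge1$, of those $x\in\Sigma(u)$ for which $B_{10/i}(x)\subset\Omega$ and
\[
\int_0^{1/i}\cE_5(x,\rho)\,\frac{d\rho}\rho\le i,\qquad\Lambda_{N-1}(x,r)\ge\frac1i,\qquad m(x,2r)\le i\,m(x,r)
\]
for all $r\le1/i$. Let $x,y\in\Sigma_i$ with $|x-y|<r\le1/i$. Let $\nu_y$ be a minimizer in the definition of $\cE_5(y,r)$, and put $e_y:=(y-x)/r$. Since $x+r\mathcal A\subset B_{5r}(y)\setminus B_{r/5}(y)$ and $m(y,r)\le2^Ni\,m(x,r)$, we have
\[
\int_{\mathcal A}|\xi\cdot\nabla u_{x,r}-e_y\cdot\nabla u_{x,r}-\nu_yu_{x,r}|^2\,d\xi\le C\,\cE_5(y,r).
\]
Comparing with the same inequality for $y=x$, we get
\[
Q_{x,r}(e_y,\nu_y-\nu_x)\le C\bigl(\cE_5(x,r)+\cE_5(y,r)\bigr).
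\]
The left-hand side is at least $1/i$ times the squared distance of $(e_y,\nu_y-\nu_x)$ from the span of the first $N-2$ eigenvectors of $Q_{x,r}$. Projecting this span to $\R^N$, we find an affine $(N-2)$-plane $\Pi$, independent of $y$, with
\begin{equation}\label{eq:plane}
r^{-2}\dist(y,\Pi)^2\le C\bigl(\cE_5(x,r)+\cE_5(y,r)\bigr).
\end{equation}

Now let $d=N-2$, and let $S\subset\Sigma_i$ be compact with $\cH^d(S)<\infty$. By the density theorem for Hausdorff measures, $S$ is exhausted up to a null set by the sets
\[
S_n:=\{x\in S:\ \cH^d(S\cap B_r(x))\le nr^d\text{ for all }r>0\}.
\]
The restriction $\mu$ of $\cH^d$ to $S_n$ satisfies the density assumption of (R1). By \eqref{eq:plane} and Fubini's theorem,
\[
\int\!\!\int_0^{1/i}\mathcal J_\mu(x,r)\,\frac{dr}r\,d\mu(x)\le Cn\int\!\!\int_0^{1/i}\cE_5(x,r)\,\frac{dr}r\,d\mu(x)<\infty.
\]
So $S$ is countably $d$-rectifiable by (R1), and $\Sigma_i$ is countably $d$-rectifiable by (R2).
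\end{proof}

We turn to Proposition~\ref{prop:point}. Its conclusions at a point are invariant under affine changes of variables: the vector field $(x-x_0)\cdot\nabla$ is preserved, and (i) implies a doubling property for $m(x_0,\cdot)$. Given $x_0\in\Omega$, we may therefore assume that $x_0=0$ and $A(0)=I$. We write $m(r):=m(0,r)$ and $S_r:=\partial B_r$. Following \cite{SW}, we set
\[
\mu(x):=\frac{A(x)x\cdot x}{|x|^2},\qquad Z(x):=\frac{A(x)x}{\mu(x)},\qquad Zu:=Z\cdot\nabla u.
\]
Then $\mu=1+O(|x|)$, $Z=x+O(|x|^2)$, $\dive Z=N+O(|x|)$ and $Z\cdot x=|x|^2$. Let $(v,w)_r:=r^{1-N}\int_{S_r}\mu vw$, with norm $\|\cdot\|_r$. Let $F_j(x,s):=c_j(x)|s|^{q_j}\chi_{\{\eps_js>0\}}/q_j$ and $\gamma_j:=2/(2-q_j)$. We define
\begin{gather*}
H(r):=\|u\|_r^2,\qquad D(r):=(u,Zu)_r,\qquad D_1(r):=r^{2-N}\int_{B_r}A\nabla u\cdot\nabla u,\\
b_j(r):=(2-q_j)\,r^{2-N}\int_{B_r}F_j(x,u),\qquad b:=\sum_jb_j,\\
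E:=D-b,\qquad T:=H+D_1+b.
\end{gather*}
By the divergence theorem,
\begin{equation}\label{eq:E}
E=D_1-\sum_j\gamma_jb_j-r^{2-N}\int_{B_r}Vu^2.
\end{equation}
Together with the Poincar\'e inequality $m\le C(H+D_1)$, this shows that for small $r$
\begin{equation}\label{eq:basic}
|E|\le CT,\qquad-E\le C(H+b),\qquad T\le C(H+E^++b).
\end{equation}
We shall also use that
\begin{equation}\label{eq:b}
b_j(r)\le Cr^2m(r)^{q_j/2},\qquad b_j(r)\le C\int_r^{2r}b_j(\rho)\,\frac{d\rho}\rho,
\end{equation}
by H\"older's inequality and because $r^{N-2}b_j$ is non-decreasing. Finally, for $s\ge1$ we put
\[
W_s:=r^{-2s}(E-sH),\qquad\text{and}\qquad\cN:=E/H\quad\text{where }H>0.
\]

\begin{lemma}\label{lem:der}
For a.e.\ $r\in(0,R)$ we have
\begin{align}
rH'&=2D+O(r)H,\label{eq:H}\\
rW_s'&=2r^{-2s}\Bigl(\|Zu-su\|_r^2+\sum_j(s-\gamma_j)b_j+O(r)(T+sH)\Bigr),\label{eq:W}\\
r\cN'&=\frac2H\Bigl(\|Zu-\cN u\|_r^2+\sum_j(\cN-\gamma_j)b_j+O(r)T\Bigr),\label{eq:N}
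\end{align}
the last one where $H>0$. The radius $R$ and the implicit constants are independent of $s$ and locally uniform in $x_0$.
\end{lemma}

\begin{proof}
The Rellich-type identities in \cite[Lemma 3.3 and Proposition 3.4]{SW} use only (A1), $A(0)=I$ and the local boundedness of the right-hand side of \eqref{eq:gen}. In our normalization they are \eqref{eq:H} and
\[
rD_1'=2\|Zu\|_r^2+O(r)D_1+2r^{2-N}\int_{B_r}\bigl(Vu+f(x,u)\bigr)Zu.
\]
With $F:=\sum_jF_j$, an integration by parts and the bound $|\nabla c_j|\le Cc_j$ give
\[
\int_{B_r}f(x,u)Zu=r\int_{S_r}F(x,u)-(N+O(r))\int_{B_r}F(x,u).
\]
We insert this in the derivative of \eqref{eq:E}. The boundary integrals of $F$ cancel, and the terms containing $V$ are $O(r^2)T$. Hence
\[
rE'=2\|Zu\|_r^2-2\sum_j\gamma_jb_j+O(r)T.
\]
Now \eqref{eq:W} and \eqref{eq:N} follow from \eqref{eq:H} and $D=E+b$ by completing the squares.
\end{proof}

We first show that the order of vanishing is finite.

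\begin{lemma}\label{lem:finite}
The function $u$ does not vanish identically on any ball. For every $x_0\in\Omega$ there are $c,s>0$ such that $H+b\ge cr^{2s}$ for small $r$.
\end{lemma}

\begin{proof}
Suppose that $H(r_1)>0$ for some $r_1<R$, and let $s_0:=1+\max_j\gamma_j$. On the open set $\{E>s_0H\}$ we have $H>0$, because $H=0$ implies $E=-b\le0$. If $R$ is small, then \eqref{eq:basic}, \eqref{eq:H} and \eqref{eq:N} give $H'\ge0$ and $\cN'\ge-C\cN$ on this set. At the right endpoint of each of its components in $(0,r_1)$ we thus have $H>0$, and either this endpoint is $r_1$ or $\cN=s_0$ there. Consequently
\[
E\le(s-1)H\quad\text{on }(0,r_1],\qquad\text{where }s:=1+e^{CR}\max\{s_0,\cN(r_1)\}.
\]
In particular, $r^{-2s}H\le-W_s$ and $T\le C(sH+b)$. Since $s-\gamma_j\ge1$, the error involving $b$ in \eqref{eq:W} can be absorbed, and we obtain $W_s'\ge CsW_s$. As $W_s(r_1)<0$, it follows that $W_s\le-c<0$ on $(0,r_1]$. By \eqref{eq:basic}, this implies $H+b\ge cr^{2s}$.

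It follows that, if $u$ vanishes near $x_0$, then it vanishes in a ball around $x_0$ whose radius is locally bounded from below. The interior of $\{u=0\}$ is therefore closed in $\Omega$, hence empty. So $r_1$ exists for every $x_0$.
\end{proof}

From now on we assume that $0\in\Sigma(u)$, and we define
\[
\beta:=\sup\{s:\ T(r)=O(r^{2s})\text{ as }r\to0^+\}.
\]
Then $\beta<\infty$ by Lemma~\ref{lem:finite}, and $\beta\ge2$ because $u\in C^{1,\alpha}_\loc$ for all $\alpha<1$. The next lemma is the main step.

\begin{lemma}\label{lem:main}
There are $r_0>0$ and a function $\nu$ of bounded variation on $(0,r_0)$ such that $H>0$ and $|E|\le CH$ on $(0,r_0)$, and
\begin{equation}\label{eq:main}
\int_0^{r_0}\frac{\|Zu-\nu(r)u\|_r^2}{H(r)}\,\frac{dr}r<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Write $b=b_-+b_0+b_+$, where the three sums contain the indices with $\gamma_j<\beta$, $\gamma_j=\beta$ and $\gamma_j>\beta$ respectively. Choose $\delta\in(0,\frac18)$ such that $\gamma_j\le\beta-2\delta$ whenever $\gamma_j<\beta$, and $2+q_j\beta>2\beta+4\delta$ whenever $\gamma_j>\beta$. By \eqref{eq:b} and the definition of $\beta$,
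\begin{equation}\label{eq:error}
b_++rT=O(r^{2\beta+4\delta}).
\end{equation}
Let $\gamma:=\max(\{1\}\cup\{\gamma_j:\gamma_j\le\beta\})$. For $s\in[\gamma,\beta+\delta]$, \eqref{eq:W} yields
\begin{equation}\label{eq:almost}
rW_s'\ge2r^{-2s}\Bigl(\|Zu-su\|_r^2+\sum_{\gamma_j\le\beta}(s-\gamma_j)b_j\Bigr)-Cr^{2\beta+4\delta-2s}.
\end{equation}
So $W_s+Cr^{2\beta+4\delta-2s}$ is non-decreasing for a suitable $C$, and $W_s(0^+)\in[-\infty,\infty)$ exists.

We claim that $W_s(0^+)<0$ for $s=\beta+\delta$. Otherwise $-Cr^{2\delta}\le W_s\le C$, and \eqref{eq:H} gives
\[
r(r^{-2s}H)'=2W_s+2r^{-2s}b+O(r^{2\delta})\ge2r^{-2s}b-Cr^{2\delta}.
\]
Integrating and using \eqref{eq:b}, we get $H+b=O(r^{2s})$. Then $T=O(r^{2s})$ by \eqref{eq:basic}, contrary to the definition of $\beta$. Thus, for small $r$,
\begin{equation}\label{eq:upper}
E\le(\beta+\delta)H-cr^{2\beta+2\delta},\qquad\text{and hence}\qquad T\le C(H+b).
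\end{equation}

\emph{Case 1: $W_\gamma(0^+)\ge0$.} This is automatic if $\gamma<\beta$. We have $E\ge\gamma H-Cr^{2\beta+4\delta}$. Together with \eqref{eq:upper}, this gives, for small $r$,
\[
H\ge cr^{2\beta+2\delta},\qquad\gamma-Cr^{2\delta}\le\cN\le\beta+\delta.
\]
Since $b=(u,Zu-\cN u)_r$, we also have
\begin{equation}\label{eq:CS}
(b/H)^2\le\|Zu-\cN u\|_r^2/H.
\end{equation}
From \eqref{eq:N}, \eqref{eq:error} and \eqref{eq:CS} we deduce that
\[
r\cN'\ge\frac{2\|Zu-\cN u\|_r^2}H-Cr^{2\delta}\Bigl(1+\frac bH\Bigr)\ge\frac{\|Zu-\cN u\|_r^2}H-Cr^{2\delta}.
\]
As $\cN$ is bounded, the lemma holds with $\nu=\cN$.

\smallskip
In the two remaining cases $\gamma=\beta$. We denote division by $r^{2\beta}$ by a hat, and we put $\theta:=1/\beta$. If $\gamma_j=\beta$, then $q_j/2=1-\theta$. So \eqref{eq:b}, \eqref{eq:error}, \eqref{eq:upper} and Young's inequality give
\begin{equation}\label{eq:hat}
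\hat b_0\le C\hat m^{1-\theta}\le C\hat T^{1-\theta},\qquad\hat T\le C(\hat H+\hat b_-+1).
\end{equation}

\emph{Case 2: $-\infty<W_\beta(0^+)<0$.} By \eqref{eq:almost},
\begin{equation}\label{eq:case2}
\int_0^{r_0}\bigl(r^{-2\beta}\|Zu-\beta u\|_r^2+\hat b_-\bigr)\frac{dr}r<\infty.
\end{equation}
In particular $\hat b_-\to0$, by \eqref{eq:b}. Suppose that $\hat H(r_n)\to0$ for some $r_n\to0$. By \eqref{eq:hat}, the functions $r_n^{-\beta}u(r_n\cdot)$ are bounded in $H^1(B_1)$. Any weak limit has zero trace, and it is homogeneous of degree $\beta$ by \eqref{eq:case2}. So it vanishes. Hence $\hat m(r_n)\to0$, and then $\hat b(r_n)\to0$. Now \eqref{eq:basic} gives $\liminf W_\beta(r_n)\ge0$, a contradiction. Thus $\hat H\ge c$ for small $r$, and the lemma holds with $\nu\equiv\beta$.

\smallskip
\emph{Case 3: $W_\beta(0^+)=-\infty$.} We use the variable $t=-\log r$, denote $d/dt$ by a dot, and consider only large $t$. If $C_1$ is large, then by \eqref{eq:almost} the function $w:=-W_\beta-C_1r^{4\delta}$ satisfies
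\begin{equation}\label{eq:wdot}
\dot w\ge2r^{-2\beta}\|Zu-\beta u\|_r^2+4\delta\hat b_-.
\end{equation}
Moreover $w\to\infty$, while $w=O(e^{\eps t})$ for every $\eps>0$ by the definition of $\beta$. Let $y:=w/\hat H\in(0,\infty]$. Since $w\le C(\hat H+\hat b_-+1)$, there is $Y\ge1$ such that $y>Y$ implies $\hat b_-\ge cw$. Therefore
\begin{equation}\label{eq:large}
\dot w\ge cw\qquad\text{where }y>Y.
\end{equation}

Where $y\le Y$, we put $P_-:=b_-/H$ and $P:=(\hat b-C_1r^{4\delta})/\hat H$, so that $D/H=\beta-y+P$. There $\hat H\ge w/Y$ is large, and \eqref{eq:hat} gives
\begin{equation}\label{eq:P}
|P|\le P_-+C\hat H^{-\theta}(2+P_-)\le2P_-+\frac\eta4,\qquad\eta:=C_2w^{-\theta},
\end{equation}
for a suitable constant $C_2$. The function $\eta$ decreases to zero. By \eqref{eq:wdot} and the Cauchy--Schwarz inequality,
\[
\frac{\dot w}w\ge\frac{2(y-P)^2+4\delta P_-}y.
\]
If $y\ge\eta$, then either $P_-\ge y/8$, or $|P|\le y/2$ by \eqref{eq:P}. Hence
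\begin{equation}\label{eq:medium}
\dot w\ge\tfrac12\min\{\delta,y\}\,w\qquad\text{where }\eta\le y\le Y.
\end{equation}
On the set $\mathcal I:=\{\eta<y<\delta\}$ we conclude that
\begin{equation}\label{eq:yeta}
\int_{\mathcal I}y\eta\,dt\le2C_2\int^\infty w^{-1-\theta}\dot w\,dt<\infty.
\end{equation}

Next, let $\mathcal D:=\|Zu-(\beta-y)u\|_r^2/H$. Then $\|Zu-\beta u\|_r^2/H=\mathcal D-2yP+y^2$, and $\frac d{dt}\log\hat H=2(y-P)+O(r)$ by \eqref{eq:H}. Using \eqref{eq:wdot} and \eqref{eq:P}, we find that on $\mathcal I$
\[
\dot y\ge2\mathcal D-2yP+4\delta P_--Cr\ge2\mathcal D-y\eta-Cr.
\]
The bounded, locally Lipschitz function $z:=\min\{\delta,\max\{y,\eta\}\}$ therefore satisfies
\[
\dot z\ge(2\mathcal D-y\eta)\chi_{\mathcal I}-Cr-|\dot\eta|\qquad\text{a.e.}
\]
By \eqref{eq:yeta}, $z$ has bounded variation and $\int_{\mathcal I}\mathcal D\,dt<\infty$. If the limit of $z$ were positive, then \eqref{eq:large} and \eqref{eq:medium} would force $w$ to grow exponentially. So $y\to0$. In particular $\hat H\to\infty$ and $E/H\to\beta$.

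We set $\nu:=\beta-z+\eta$. On $\mathcal I$ we have
\[
\|Zu-\nu u\|_r^2/H\le2\mathcal D+2\eta^2\le2\mathcal D+2y\eta.
\]
Outside $\mathcal I$ we have $y\le\eta$ and $\nu=\beta$, so \eqref{eq:wdot} gives
\[
\|Zu-\nu u\|_r^2/H\le y\dot w/(2w)\le C_2w^{-1-\theta}\dot w.
\]
Both bounds are integrable in $t$ over the respective sets, and \eqref{eq:main} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:point}]
The first assertion is contained in Lemma~\ref{lem:finite}. Let $\nu_0:=\nu(0^+)$. By \eqref{eq:main} and the Cauchy--Schwarz inequality, $D/H-\nu\in L^2(dr/r)$. Hence \eqref{eq:H} implies that, as $r\to0^+$,
\[
\frac{\log H(r)}{2\log r}\to\nu_0,\qquad\frac{H(\rho r)}{H(r)}\to\rho^{2\nu_0}\quad\text{locally uniformly in }\rho\in(0,\infty).
\]
In particular $\nu_0\ge\beta>0$, and so $m$ is comparable to $H$. Since $b=D-E$ and $|E|\le CH$, we have $\int_r^{2r}b\,d\rho/\rho\le CH(r)$. Thus $T\le CH$ by \eqref{eq:b} and \eqref{eq:basic}. It follows that $\nu_0=\beta$ and that $u_{0,r}$ is bounded in $H^1(B_L)$ for every $L$. The blow-up limits are nonzero by Rellich's theorem.

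Since $Z=x+O(|x|^2)$, we further obtain
\begin{multline*}
\int_{B_L\setminus B_{1/L}}|\xi\cdot\nabla u_{0,r}-\nu(r)u_{0,r}|^2\,d\xi\\
\le C_L\Bigl(\int_{r/L}^{Lr}\frac{\|Zu-\nu(\rho)u\|_\rho^2}{H(\rho)}\,\frac{d\rho}\rho+\Bigl(\operatorname*{osc}_{[r/L,Lr]}\nu\Bigr)^2+r^2\Bigr).
\end{multline*}
By Lemma~\ref{lem:main}, the right-hand side tends to zero and is integrable with respect to $dr/r$. This proves \eqref{eq:dini}, and it shows that the blow-up limits are homogeneous of degree $\beta$.

Finally, under the assumption of (ii) we have $\sum_jF_j(x,u)\ge c|u|^q$ near $0$. The family $u_{0,r}$ is relatively compact in $L^2(B_1)$ and its limits are nonzero, so $\|u_{0,r}\|_{L^q(B_1)}\ge c$. Therefore $cr^2m^{q/2}\le b\le Cm$, which is (ii).
\end{proof}

\appendix
\section{}

This appendix contains the proof of Theorem~\ref{thm:plane}. We use Delort's compactness theorem \cite{De,EM}: if $v_n\rightharpoonup v$ in $H^1$ on a planar disc and $\Delta v_n\le0$, then $(\partial_zv_n)^2\to(\partial_zv)^2$ in the sense of distributions. The same tool is used in \cite{VW}.

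\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We take $x_0=0$ and keep the notation of Section~\ref{sec:general}. Now $\gamma=2$ and $b(r)=\int_{B_r}u^+$. Since $H=o(r^4)$, Case 1 of Lemma~\ref{lem:main} occurs. So $\cN\to\beta$, and $b/H\in L^2(dr/r)$ by \eqref{eq:CS}. As $b$ is monotone and $H$ is doubling, $b/H\to0$.

The equation implies that
\begin{equation}\label{eq:hopf}
\partial_{\bar z}(\partial_zu)^2=\tfrac12\partial_zu\,\Delta u=-\tfrac12\partial_zu^+.
\end{equation}
Let $v$ be the blow-up limit of $v_n=u_{0,r_n}$, and put $\lambda_n:=r_n^2/\sqrt{m(r_n)}\to\infty$. Then $\partial_{\bar z}(\partial_zv_n)^2=-\frac12\lambda_n\partial_zv_n^+$. Moreover,
\[
\lambda_n\int_{B_L}v_n^+=\frac{b(Lr_n)}{m(r_n)}\to0\qquad\text{for every }L.
\]
Hence $v\le0$, and $(\partial_zv)^2$ is an entire function by Delort's theorem. It is nonzero and homogeneous of degree $2\beta-2$. So $k:=2\beta\ge4$ is an integer and $(\partial_zv)^2=\alpha z^{k-2}$ with $\alpha\ne0$. Euler's identity $\beta v=2\re(z\partial_zv)$ gives
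\[
v=-\frac4k\,\bigl|\re(\sqrt\alpha\,z^{k/2})\bigr|.
\]
The value of $|\alpha|$ is fixed by the normalization of $v$.

Now let $k\ge5$. Then $\cN\to\beta>2$, and \eqref{eq:N} shows that $b/H\in L^1(dr/r)$. Hence $\sum_i(b/H)(2^{-i})<\infty$, the sum being taken over large $i$. Let $\zeta\in C_c^\infty(B_1)$ be equal to $1$ on $B_{1/2}$, put $\zeta_r:=\zeta(\cdot/r)$, and define
\[
\phi(r):=\int(\partial_zu)^2\,z^{1-k}\,\partial_{\bar z}\zeta_r\,dx.
\]
Along every blow-up sequence as above,
\begin{equation}\label{eq:phi}
\frac{r_n^k\,\phi(r_n)}{m(r_n)}\to\alpha\int z^{-1}\partial_{\bar z}\zeta\,dx=-\pi\alpha.
\end{equation}
In particular, $|\phi(r)|$ is comparable to $r^{-k}H(r)$ for small $r$. For $\rho\in[r/2,r]$ we test \eqref{eq:hopf} with $z^{1-k}(\zeta_r-\zeta_\rho)$ and obtain
\[
|\phi(r)-\phi(\rho)|\le Cr^{-k}b(r)\le C\,\frac{b(r)}{H(r)}\,|\phi(r)|.
\]
Thus $\phi(r)$ has a finite nonzero limit as $r\to0^+$. By \eqref{eq:phi}, $r^{-k}m(r)$ has a finite positive limit, and $\alpha$ does not depend on the sequence. This gives the asserted convergence.
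\end{proof}

\end{document}
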